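\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{a4}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\M{\mathcal{M}}
\newcommand\N{\mathcal{N}}
\newcommand\bL{\boldsymbol{\Lambda}}
\newcommand\dist{\operatorname{dist}}
\newcommand\vol{\operatorname{vol}}
\newcommand\pf{\noindent{\em Proof.} }
\newcommand\qed{\hfill$\Box$\medskip}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Definition}{Definition}

\title{Asymptotic quasi-ergodicity of a weakly interacting gas on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider $N\ge2$ identical particles which move on a closed surface and interact through a pair potential $\eps V$. We prove that for a $C^\infty$-generic Riemannian metric, a generic smooth or analytic $V$, any $\delta>0$ and all sufficiently small $\eps$, there is a trajectory which is $\delta$-dense in the whole energy level. It needs a time of order $\eps^{-1}$, which is optimal. Equivalently, for a fixed potential the quasi-ergodic hypothesis holds asymptotically at high energy.

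The free motion need not be close to an integrable or an Anosov flow, and it may contain chaotic zones separated by KAM tori. The trajectory gets past these barriers by cooling one particle until its entire state becomes a slow variable, which the other particles can steer.
\end{abstract}

\section{Introduction}

Let $Q$ be a closed connected Riemannian manifold of dimension $n\ge2$. A gas of $N\ge2$ particles in $Q$ is described by the Hamiltonian function
\begin{equation}\label{Eq:H}
H_\eps=\sum_{i=1}^N\frac{|p_i|^2}2+\eps G,\qquad G=\sum_{i<j}V(q_i,q_j),
\end{equation}
where $V$ is a symmetric function on $Q\times Q$. We study its flow $\Phi^t$ on the level $\M_\eps=\{H_\eps=\frac12\}$. After a rescaling of momenta and time, this is also the flow of the gas with the fixed potential $V$ at the energy $1/(2\eps)$.

Let $\pi:Y\to Q$ be the unit cotangent bundle, $\varphi^t$ the geodesic flow on $Y$, and $X$ its generator. We describe a moving particle by its speed $r_i=|p_i|$ and the point $y_i=(q_i,p_i/r_i)\in Y$. Then
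\begin{equation}\label{Eq:motion}
\dot y_i=r_iX(y_i)+O(\eps),\qquad \dot r_i=-\eps X_iG,
\end{equation}
where $X_i$ is the derivative along $X$ in the variable $y_i$. So the speeds are slow variables. The {\em frozen system}, obtained at $\eps=0$, is the product $\varphi_r^t=\prod_i\varphi^{r_it}$ of geodesic flows.

According to the quasi-ergodic hypothesis, a typical Hamiltonian system has a dense trajectory on a typical connected energy level (see \cite{Her}). This is true in the $C^2$ topology \cite{BFRV}. In high smoothness it fails for two degrees of freedom, because KAM tori divide the energy level. For smooth systems on cotangent bundles with more degrees of freedom the problem is, to our knowledge, open. Its asymptotic form asks whether an arbitrarily weak interaction produces trajectories which are $\delta$-dense, with $\delta\to0$ as $\eps\to0$.

When the frozen system is integrable, this is a form of the problem of Arnold diffusion. Trajectories which connect prescribed values of the actions are constructed in \cite{KZ,CX} for convex systems and in the recent preprint \cite{Gul} for analytic ones. At the opposite extreme, weakly coupled geodesic flows in negative curvature exchange energy according to a diffusion process \cite{DL}. A general geodesic flow belongs to neither class. It can have chaotic zones and infinitely many nested elliptic islands, and there is no global normal form or statistical description to start from.

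For such systems one can work near a horseshoe. Following Gelfreich and Turaev \cite{GT}, Br\"annstr\"om and Gelfreich \cite{BG} showed that switching between periodic orbits of a fast horseshoe moves the slow variables along prescribed paths, and they asked whether the slow component of a trajectory can be dense. Arbitrary curves in the slow space are shadowed in \cite{BDG}. Robustly transitive sets modelled on the product of a horseshoe and a manifold are constructed in \cite{NP}; see also \cite{Par}. In these constructions the fast component stays near one hyperbolic set, which in general is a small part of the fast phase space.

In this paper we control the slow and the fast variables together, and prove the asymptotic quasi-ergodic hypothesis for a generic gas on any closed surface. We do not know of an earlier result of this kind for generic smooth systems which are far from both integrable and uniformly hyperbolic ones.

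The main difficulty is to move a particle between two horseshoes which the frozen system does not connect. Nothing is known about the dynamics in between, and it can be more unstable than the horseshoes of the other particles, so normal hyperbolicity is not available. We overcome this by changing the division into fast and slow variables along the trajectory. First, the particle stays near its horseshoe and gives almost all its energy to the others. Its position and momentum are then slow, and the mechanism of \cite{BG} carries it to any other horseshoe. There it receives its energy back. This construction works in every dimension. On a generic surface horseshoes are dense in $Y$, by the closing lemma of Liu and Ures \cite{LU} and Li and Li \cite{LL} and the homoclinic theorem of Contreras and Oliveira \cite{CO}.

Section~\ref{Se:main} contains the statements. In Section~\ref{Se:gen} we show that our two assumptions on the potential are generic. Section~\ref{Se:discs} describes the full system near a product of horseshoes over a bounded time. In Section~\ref{Se:drift} we use this description to control the speeds and the state of a cold particle. The theorems are proved in Section~\ref{Se:proof}.

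\section{Accessibility and almost dense trajectories\label{Se:main}}

We take potentials from a Banach or Fr\'echet space $\mathcal V$ which is continuously and densely embedded in the space $C^3_{\rm sym}$ of symmetric $C^3$ functions on $Q\times Q$. Examples are the symmetric functions of class $C^k$, $3\le k\le\infty$, and the symmetric real-analytic functions with a bounded extension to a fixed small complex neighbourhood of $Q\times Q$.

\begin{Definition}
A sequence of open sets $U_1,\dots,U_m\subset T^*Q^N$ is {\em accessible} if there are $C>0$ and $\eps_0>0$ with the following property. For every $\eps\in(0,\eps_0)$ and all times satisfying
\[
t_1=0,\qquad t_{k+1}\ge C(t_k+\eps^{-1}),
\]
there is a trajectory $x(t)\in\M_\eps$ such that $x(t_k)\in U_k$ for $k=1,\dots,m$.
\end{Definition}

\begin{Theorem}\label{Thm:main}
Let $Q$ be a closed connected surface. For every metric from a residual set of $C^\infty$ Riemannian metrics on $Q$, there is a residual set of potentials $V\in\mathcal V$ such that, for every $N\ge2$, every finite sequence of open sets which intersect $\M_0$ is accessible.
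\end{Theorem}

For $m=2$ this is an asymptotic form of topological mixing: $\Phi^t(U_1\cap\M_\eps)$ intersects $U_2$ for all $t\ge C\eps^{-1}$. Covering $\M_0$ by small balls we obtain the following statement.

\begin{Corollary}\label{Co:dense}
For these metrics and potentials, every $N\ge2$ and every $\delta>0$, there is $C>0$ such that for all sufficiently small $\eps>0$ some trajectory segment of duration $C\eps^{-1}$ is $\delta$-dense in $\M_\eps$.
\end{Corollary}

The order of the time cannot be improved, since the kinetic energy of a particle changes at a rate $O(\eps)$.

Theorem~\ref{Thm:main} follows from a result valid in any dimension.

\begin{Definition}
A {\em horseshoe} is a compact, locally maximal, hyperbolic invariant set $\Lambda\subset Y$ on which $\varphi^t$ is topologically mixing.
\end{Definition}

A single closed orbit is not a horseshoe. We use the standard theory of hyperbolic sets as presented in \cite{Bow,FH}. Let $\mathcal F$ be a finite or countable family of horseshoes. We make two assumptions on $V$.

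\begin{itemize}
\item[{[A1]}] Every $\Lambda\in\mathcal F$ carries invariant probability measures $\lambda_0,\dots,\lambda_{2n}$ such that the differentials of the functions
\[
J_a(q)=\int V(\pi y,q)\,d(\lambda_a-\lambda_0)(y),\qquad a=1,\dots,2n,
\]
span $T_q^*Q$ at every $q\in Q$.

\item[{[A2]}] For all $\Lambda,\Lambda'\in\mathcal F$ and all $s>0$, the flow $\varphi^t\times\varphi^{st}$ on $\Lambda\times\Lambda'$ has two invariant probability measures for which the integrals of $X'V$ are non-zero and have opposite signs. Here $X'V$ is the derivative of $V(\pi y,\pi y')$ along $X$ in the variable $y'$.
\end{itemize}

The first assumption says that a fast particle can vary the mean force on a slow one in every direction. It is a spanning condition of the kind used in \cite{BDG}, for the averaged potentials introduced in the last section of \cite{BG}. The second says that two particles can pass energy in either direction at any ratio of speeds. Let
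\[
\Delta=\{r\in(0,\infty)^N:\ |r|=1\}.
\]

\begin{Theorem}\label{Thm:gen}
Let $n\ge2$. Assumptions {\rm[A1]} and {\rm[A2]} hold on a residual subset of $\mathcal V$. Whenever they hold, a sequence $U_1,\dots,U_m$ is accessible provided each $U_k$ contains a point $(r,y)$ such that $r\in\Delta$ and each of $y_1,\dots,y_N$ belongs to a horseshoe from $\mathcal F$.
\end{Theorem}

No connection between different horseshoes is assumed.

\begin{Corollary}
Suppose that the geodesic flow has a horseshoe and $V$ is generic. Then for all small $\eps$ the gas can pass between prescribed neighbourhoods of any two distributions of its energy among the particles in time $O(\eps^{-1})$. If $Q$ has negative curvature, the conclusion of Corollary~\ref{Co:dense} holds in any dimension.
\end{Corollary}

For the last statement we note that $Y$ itself is then a horseshoe.

\section{Averaged potentials and resonant exchange of energy\label{Se:gen}}

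In this section we prove the first assertion of Theorem~\ref{Thm:gen}.

\begin{Lemma}\label{Le:trans}
Let $\mathcal L_s:C^3_{\rm sym}\to\R^l$ be a $C^1$ family of bounded linear maps, with $s$ in a manifold of dimension $e$. Suppose that $\operatorname{rank}\mathcal L_s>e$ for all $s$ in a compact set $S$. Then the set of $V\in\mathcal V$ such that $\mathcal L_sV\ne0$ for all $s\in S$ is open and dense.
\end{Lemma}

\pf Openness follows from compactness. Since $\mathcal V$ is dense and $S$ is compact, there is a finite-dimensional subspace $W\subset\mathcal V$ on which every $\mathcal L_s$, $s\in S$, has rank greater than $e$. For any $V$, the set $\{(s,w)\in S\times W:\mathcal L_s(V+w)=0\}$ lies locally in a $C^1$ manifold of dimension $\dim W-1$. Hence its projection to $W$ has measure zero.
\qed

We compute ranks on potentials of the form $V(q,q')=g(q)g(q')$, with the help of the following remark. If $\alpha$ and $\alpha'$ are non-zero complex-valued linear functionals on $C^\infty(Q)$, then the quadratic form $\alpha(g)\alpha'(g)$ is non-zero, and it determines $\alpha,\alpha'$ up to order and constant factors. This is unique factorisation of polynomials, applied on finite-dimensional subspaces.

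\begin{Lemma}\label{Le:A1}
For a given horseshoe, {\rm[A1]} holds on an open dense subset of $\mathcal V$.
\end{Lemma}

\pf A horseshoe contains infinitely many closed orbits. Let $\lambda_0,\dots,\lambda_{2n}$ be carried by orbits which project to geometrically distinct closed geodesics. The measures $\pi_*\lambda_a$ are mutually singular, so the functionals $\alpha_a=\pi_*(\lambda_a-\lambda_0)$ are linearly independent. For a unit vector $v\in T_qQ$ put $\mathcal L_vV=(dJ_a(q)v)_{a=1}^{2n}$. On $V=g\otimes g$ its components equal $\alpha_a(g)\,dg(q)v$, and by the remark they are linearly independent. The rank is $2n$, while unit vectors form a compact manifold of dimension $2n-1$. So Lemma~\ref{Le:trans} applies.
\qed

For [A2] we use a Melnikov integral, as in the work on energy growth in forced geodesic flows \cite{BT,DLS,GL}. Let $\omega\ne0$ and let $\gamma\subset\Lambda$ be a closed orbit whose period $T_\gamma$ satisfies
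\begin{equation}\label{Eq:nonres}
e^{i\omega T_\gamma}\ne\pm1 .
\end{equation}
Such an orbit exists, because the periods in a mixing hyperbolic set do not lie in a discrete subgroup of $\R$. Let $\Gamma\subset\Lambda$ be a homoclinic orbit, asymptotic to $\gamma(t)$ as $t\to-\infty$ and to $\gamma(t+t_+)$ as $t\to+\infty$. For $\psi\in C^1(Y,\mathbb C)$ let $f$ be the unique $T_\gamma$-periodic solution of $f'+i\omega f=\psi\circ\gamma$, and put
\begin{align*}
M(\psi,\omega)={}&f(0)-f(t_+)+\int_{-\infty}^0\bigl[\psi(\Gamma(t))-\psi(\gamma(t))\bigr]e^{i\omega t}dt\\
&+\int_0^\infty\bigl[\psi(\Gamma(t))-\psi(\gamma(t+t_+))\bigr]e^{i\omega t}dt .
\end{align*}
The integrands decay exponentially. So $M$ is a bounded linear functional of $\psi$, which depends smoothly on $\omega$ as long as \eqref{Eq:nonres} holds. As $a\to-\infty$ and $b\to+\infty$,
\begin{equation}\label{Eq:mel}
\int_a^b\psi(\Gamma(t))e^{i\omega t}dt=M+f(b+t_+)e^{i\omega b}-f(a)e^{i\omega a}+o(1).
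\end{equation}

\begin{Lemma}\label{Le:growth}
If $M(\psi,\omega)\ne0$, there are $c>0$, points $y_l\in\Lambda$ and times $t_l\to\infty$ such that
\[
\Bigl|\int_0^{t_l}\psi(\varphi^ty_l)e^{i\omega t}dt\Bigr|\ge ct_l .
\]
\end{Lemma}

\pf Put $A(y,t)=\int_{-t}^0\psi(\varphi^\tau y)e^{i\omega\tau}d\tau-f(0)$. Fix a small $\eta>0$ and then a large integer $k_0$. Let $a=-kT_\gamma$ with $k\ge k_0$, and $b=k_0T_\gamma-t_+$. Both $\Gamma(a)$ and $\Gamma(b)$ are within $\eta/2$ of $\gamma(0)$.

Suppose that $y\in\Lambda$ is within $\eta$ of $\gamma(0)$. The local product structure gives a point $y'\in\Lambda$ on the strong unstable manifold of $y$ and on the strong stable manifold of $\Gamma(a+s)$, where $s$ and both distances are $O(\eta)$. Let $L=b-a-s$. If $k_0$ is large, $\varphi^Ly'$ is again within $\eta$ of $\gamma(0)$. The orbit of $y'$ converges exponentially to that of $y$ in the past and to that of $\Gamma(a+s)$ in the future. Hence $A(y',t)=A(y,t)+O(\eta)$, and \eqref{Eq:mel} gives
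\[
\int_0^L\psi(\varphi^\tau y')e^{i\omega\tau}d\tau=e^{i\omega kT_\gamma}M+f(0)(e^{i\omega L}-1)+O(\eta).
\]
Therefore, uniformly in $t$ and $k$,
\[
A(\varphi^Ly',t+L)=e^{-i\omega L}\bigl(A(y,t)+e^{i\omega kT_\gamma}M\bigr)+O(\eta).
\]
By \eqref{Eq:nonres}, we can choose $k$ from a fixed finite range so that the angle between the two terms in the bracket is at most $\pi/3$. Then $|A|$ grows by at least $|M|/2-O(\eta)\ge|M|/4$, while $t$ grows by a bounded amount. Repeating this operation we obtain the required orbit segments.
\qed

\begin{Lemma}\label{Le:A2}
For a given pair of horseshoes, {\rm[A2]} holds on a residual subset of $\mathcal V$.
\end{Lemma}

\pf Take a closed orbit $\gamma'\subset\Lambda'$ of least period $T'$. For $k=1,2,3$ put
\[
\psi_k(y)=\int_0^{T'}V(\pi y,\pi\gamma'(\tau))e^{-2\pi ik\tau/T'}d\tau,\qquad \omega_k=\frac{2\pi ks}{T'} .
\]
We cover $(0,\infty)$ by countably many compact intervals of $s$, on each of which \eqref{Eq:nonres} holds for $\omega_k$ with a fixed orbit $\gamma=\gamma_k$. On such an interval define $\mathcal L_sV=(M(\psi_k,\omega_k))_{k=1}^3\in\mathbb C^3$.

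First we show that $\mathcal L_sV\ne0$ implies [A2] for this $s$. Suppose that the $k$-th component is non-zero, and take $y_l,t_l$ from Lemma~\ref{Le:growth}. Let $\nu$ be a limit point of the time averages along $(\varphi^ty_l,\gamma'(st))$, $0\le t\le t_l$. It is an invariant measure on $\Lambda\times\gamma'$. The function
\[
\Theta(\tau)=\int V(\pi y,\pi\varphi^\tau y')\,d\nu
\]
is $T'$-periodic, and along a subsequence
\[
\int_0^{T'}\Theta(\tau)e^{-2\pi ik\tau/T'}d\tau=\lim\frac1{t_l}\int_0^{t_l}\psi_k(\varphi^ty_l)e^{i\omega_kt}dt\ne0 .
\]
So $\Theta$ is not constant, and $\Theta'$ takes both signs. This proves [A2], since $\Theta'(\tau)$ is the integral of $X'V$ over the invariant measure $(\mathrm{id}\times\varphi^\tau)_*\nu$.

By Lemma~\ref{Le:trans} it remains to check that the real rank of $\mathcal L_s$ is at least two. On $V=g\otimes g$ its components are $\ell_k(g)\alpha_k(g)$, where
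\[
\ell_k(g)=M(g\circ\pi,\omega_k),\qquad \alpha_k(g)=\int_0^{T'}g(\pi\gamma'(\tau))e^{-2\pi ik\tau/T'}d\tau .
\]
The $\alpha_k$ are linearly independent, because $\pi\gamma'$ has finitely many self-intersections. The non-closed geodesic $\pi\Gamma$ meets itself and $\pi\gamma$ only non-tangentially, hence at countably many points. So it passes exactly once through some point outside $\pi\gamma$. If $g\ge0$ is a narrow bump at that point, then $\ell_k(g)=\int g(\pi\Gamma(t))e^{i\omega_kt}dt\ne0$.

Thus the three quadratic forms $\ell_k\alpha_k$ are non-zero. If the rank were one, they would be proportional, and one quadratic form would have three independent linear factors. This is impossible.
\qed

Since $\mathcal F$ is countable, the first assertion of Theorem~\ref{Thm:gen} follows. From now on $V$ is fixed and satisfies [A1] and [A2].

\section{Dynamics near the horseshoes of the frozen system\label{Se:discs}}

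We use two divisions of the variables. In the first, all particles are fast, and we put $I=\{1,\dots,N\}$. In the second, one particle $j$ is {\em cold} and $I$ consists of the other indices. For the cold particle we introduce a small parameter $\sigma$ and write
\[
p_j=\sigma P,\qquad z=(q_j,P),\qquad \mu=\eps/\sigma^2 .
\]
The fast particles obey \eqref{Eq:motion}, with a remainder which is $O(\eps)$ in $C^1$ uniformly in $\sigma$. The cold one obeys
\begin{equation}\label{Eq:cold}
\dot z=\sigma X_K(z)+\sigma\mu\,\Xi(y,z),\qquad \Xi=\bigl(0,-\partial G/\partial q_j\bigr).
\end{equation}
Here $K=|P|^2/2$, and $X_F$ denotes the Hamiltonian vector field of a function $F$ on $T^*Q$. Let $\Psi^\tau$ be the flow of $X_K$.

A {\em regime} consists of one of these divisions, horseshoes $\Lambda_i\in\mathcal F$ for $i\in I$, and a compact set $R\subset(0,\infty)^I$. In a given regime we write $y=(y_i)_{i\in I}$, $r=(r_i)_{i\in I}$, $\bL=\prod_{i\in I}\Lambda_i$, and $\varphi^s=\prod_{i\in I}\varphi^{s_i}$ for $s\in\R^I$. A point is {\em in range} if $r\in R$ and $\frac12\le|P|\le2$.

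We treat the two divisions together. If there is a cold particle, {\em small parameters} means small $\sigma$ and $\mu$. Otherwise it means small $\eps$, and all statements about $z$ are to be omitted. Constants in this section depend on the regime but not on the parameters.

Extend the splitting $E^u\oplus E^{cs}$ continuously to a neighbourhood of $\bL$ in $Y^I$, and use a metric in which it is orthogonal. The bundle $E^{cs}$ includes the flow directions of all the factors. For a vector $v=(v^u,v^{cs},v_r,v_z)$ consider the cone condition
\begin{equation}\label{Eq:cone}
|v^{cs}|\le|v^u|,\qquad |v_r|\le B\eps|v^u|,\qquad |v_z|\le B\sigma\mu|v^u| .
\end{equation}
An {\em unstable disc} is a compact ball, for the induced metric, in a $C^1$ submanifold of $\M_\eps$ which has dimension $\dim E^u$ and whose tangent vectors satisfy \eqref{Eq:cone}. The slow variables are almost constant on such a disc.

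\begin{Lemma}\label{Le:discs}
There are $B,t_*>0$ and a product $\N$ of compact isolating neighbourhoods of the $\Lambda_i$ with the following property. For every sufficiently small $\rho>0$ there is $\eta\in(0,\rho)$ such that for small parameters:
\begin{itemize}
\item[\rm(i)] Every point of $\M_\eps$ in range with $\dist(y,\bL)\le\rho$ is the centre of an unstable disc of any radius $a\le\rho$.

\item[\rm(ii)] Suppose that the centre of an unstable disc $D$ of radius $a\le\rho$ stays in range, with $\dist(y,\bL)\le\rho$, for a time $t\ge t_*$. Then $\Phi^t(D)$ contains an unstable disc of radius $\min\{\rho,2^{\lfloor t/t_*\rfloor}a\}$ around the image of the centre. During this time the trajectories which end in the new disc have $y\in\N$, and they differ from the trajectory of the centre by $O(\eps)$ in $r$ and by $O(\sigma\mu)$ in $z$.

\item[\rm(iii)] Let $D$ have radius $\rho$, and let its centre satisfy $\dist(y,w^0)\le\eta$ with $w^0\in\bL$. For every $w\in\bL$ within $\eta$ of $w^0$ there is a point of $D$, within $\rho/2$ of the centre, whose component $y'$ lies on the local strong stable manifold of $\varphi^{s}w$, where $s=s(D,w)\in\R^I$ and $|s|\le1$. The forward frozen orbit of $y'$ stays within $\rho/2$ of $\bL$. Moreover, $s(D,w)-s(D,w^0)\to0$ as $\dist(w,w^0)\to0$, uniformly in $D$ and $w^0$.
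\end{itemize}
\end{Lemma}

\pf On $\bL$ we have $\|D\varphi_r^t|_{E^{cs}}\|\le C_0$ for all $t\ge0$, with $C_0\ge1$. Choose $t_*$ so that $D\varphi_r^t$ expands $E^u$ at least $5C_0$ times for $t\ge t_*$ and all $r$ near $R$. Let $v$ satisfy \eqref{Eq:cone} and let $\bar v=D\Phi^tv$ with $t\in[t_*,2t_*]$. For small parameters $|v|\le2|v^u|$. If $\N$ is also small, continuity gives
\[
|\bar v^u|\ge4C_0|v^u|,\qquad |\bar v^{cs}|\le2C_0|v^u| .
\]
The variational equations of \eqref{Eq:motion} and \eqref{Eq:cold} give
\[
|\bar v_r|\le|v_r|+C\eps|v|,\qquad |\bar v_z|\le2|v_z|+C\sigma\mu|v|,
\]
where $C$ does not depend on $B$. These two bounds also hold for $0\le t\le t_*$. If $B\ge C$, then $\bar v$ satisfies \eqref{Eq:cone} and $|\bar v|\ge2|v|$.

To prove (ii), divide $[0,t]$ into $\lfloor t/t_*\rfloor$ intervals with lengths in $[t_*,2t_*]$, and cut the image down to radius at most $\rho$ after each interval. The retained points stay within $O(\rho)$ of the trajectory of the centre, so the estimates above apply to them when $\rho$ is small.

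For (i), take a disc in $Y^I$ through $y$ which is almost tangent to $E^u$. Keep $z$ and all but one of the speeds constant, and find the last speed from $H_\eps=\frac12$. Its derivative along the disc is $O(\eps)$, so \eqref{Eq:cone} holds if $B$ was chosen large enough.

For (iii), use a chart in which the splitting is almost constant. The projection of $D$ to $Y^I$ contains a graph over a ball of radius comparable to $\rho$ in $E^u$, with Lipschitz constant at most $2$. The union over small $s$ of the local strong stable manifolds of $\varphi^sw$ is a graph over $E^{cs}$ with Lipschitz constant at most $1/4$, and it depends continuously on $w$. For $\eta\ll\rho$ the contraction principle gives a unique intersection point. It lies at a distance $O(\eta)$ from the centre and depends on $w$ with a modulus of continuity independent of $D$.
\qed

We call an unstable disc {\em ready} if it has radius $\rho$ and its centre is in range with $\dist(y,\bL)\le\eta$. For a probability measure $\nu$ on $\bL$ which is invariant under a frozen flow, put
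\[
b(\nu)=-\Bigl(\int X_iG\,d\nu\Bigr)_{i\in I},\qquad \xi(\nu,z)=\int\Xi(y,z)\,d\nu(y).
\]
The marginals of $\nu$ are invariant under $\varphi^t$. So the terms of $G$ which involve the cold particle contribute nothing to $b(\nu)$.

The next lemma shows that any such measure can be used to average the slow motion for one {\em step}, and that the following step can be chosen freely. Sums involving $z$ are taken in the charts of a fixed finite atlas.

\begin{Lemma}\label{Le:step}
Let $r^0$ be an interior point of $R$, let $\nu_1,\dots,\nu_k$ be $\varphi_{r^0}^t$-invariant probability measures on $\bL$, and let $\beta>0$. There are $T>0$ and a neighbourhood $\mathcal O$ of $r^0$ such that the following holds for small parameters.

Let $D$ be a ready disc whose centre $(y,r,z)$ has $r\in\mathcal O$ and $\frac23\le|P|\le\frac32$. For every convex combination $\nu$ of $\nu_1,\dots,\nu_k$, every $t\in[T,2T]$ and every $y^*\in\bL$, the set $\Phi^t(D)$ contains a ready disc whose centre $(\bar y,\bar r,\bar z)$ satisfies $\dist(\bar y,y^*)\le\beta$ and
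\begin{align}
|\bar r-r-\eps t\,b(\nu)|&\le\beta\eps t,\label{Eq:stepr}\\
|\bar z-\Psi^{\sigma t}z-\sigma\mu t\,\xi(\nu,z)|&\le\beta\sigma\mu t .\label{Eq:stepz}
\end{align}
During the step, the trajectories which end in the new disc have $y\in\N$.
\end{Lemma}

\pf We use the specification property of mixing hyperbolic sets \cite{Bow}. For every $\beta'>0$ there is $T_0$ such that any finite collection of orbit segments, placed on time intervals separated by gaps of length at least $T_0$, is followed within $\beta'$ on these intervals by a single orbit. No change of time is needed. Indeed, by mixing, each new segment can be reached at its prescribed time from a small strong unstable manifold of the end of the preceding one, and these corrections decay exponentially in the past. The property therefore passes to the product flow $\varphi_{r^0}^t$ on $\bL$.

The functions $X_iG$ and $\Xi$, regarded as functions of $y$ with parameter $z$, form a compact family. By the ergodic decomposition and Birkhoff's theorem, their integrals over each $\nu_l$ are approximated, as well as we wish, by convex combinations of long time averages along finitely many orbits. We follow these orbits for the appropriate fractions of $[0,t]$.

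Take $w^0$ as in Lemma~\ref{Le:discs}(iii) and put $s^0=s(D,w^0)$. For small $\beta'$ and large $T$, chosen independently of $\nu$ and $D$, we obtain $\tilde w\in\bL$ such that
\begin{itemize}
\item $\tilde w$ is $\beta'$-close to $\varphi^{s^0}w^0$, and $\varphi_{r^0}^t\tilde w$ is $\beta'$-close to $y^*$;
\item the averages of $(-X_iG)_{i\in I}$ and $\Xi$ along its orbit over $[0,t]$ are within $\beta/4$ of $b(\nu)$ and $\xi(\nu,z)$.
\end{itemize}
Apply Lemma~\ref{Le:discs}(iii) to $w=\varphi^{-s^0}\tilde w$. It gives $x'=(y',r',z')\in D$ such that the frozen orbit of $y'$ converges exponentially to that of $\varphi^{s-s^0}\tilde w$. The shift $s-s^0$ tends to zero with $\beta'$. So, for small $\beta'$ and large $T$, the averages along the frozen orbit of $y'$ have error at most $\beta/2$, and its end point is within $\frac12\min\{\beta,\eta\}$ of $y^*$.

By \eqref{Eq:cone}, $|r'-r|=O(\eps)$ and $|z'-z|=O(\sigma\mu)$, with constants independent of $T$. We take $T\ge t_*$ so large that these differences are less than $\beta\eps T/8$ and $\beta\sigma\mu T/8$.

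Now $T$ is fixed. If $\mathcal O$ and the parameters are small, then on $[0,2T]$ the $y$-component of the true trajectory of $x'$ is arbitrarily close to the frozen orbit of $y'$, and its $z$-component is arbitrarily close to $z$. Integrating the equation for $r$, and applying variation of constants to \eqref{Eq:cold}, we obtain \eqref{Eq:stepr} and \eqref{Eq:stepz} for the point $\Phi^tx'$. Finally, $D$ contains a disc of radius $\rho/2$ around $x'$, and Lemma~\ref{Le:discs}(ii) gives a ready disc around $\Phi^tx'$.
\qed

Each new disc lies in the image of the previous one. Hence a sequence of steps is realised by the true trajectory of any point of its last disc.

Discs in different regimes have different dimensions. The following lemma allows us to change the regime at the cost of waiting.

\begin{Lemma}\label{Le:restart}
Fix a regime, a small $\sigma$ if there is a cold particle, a number $\delta>0$, and arbitrary compact isolating neighbourhoods of the $\Lambda_i$. There is $C>0$ such that the following holds for small $\eps$.

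Let $x(t)\in\M_\eps$ be a trajectory which is in range on $[t',t'']$, with all $y_i$, $i\in I$, in these neighbourhoods. Suppose that $t'\ge0$ and $t''\ge C(t'+1)$. Then at some time in $[t',t'']$ it is the centre of a ready disc, all of whose points have trajectories within $\delta$ of $x(t)$ on $[0,t']$.
\end{Lemma}

\pf There is $T_1$ such that $\dist(y(t),\bL)\le\eta$ on $[t'+T_1,t''-T_1]$ for all small $\eps$. Otherwise a limit with $T_1\to\infty$ and $\eps\to0$ would give a complete orbit of $\varphi^t$ which lies in an isolating neighbourhood of some $\Lambda_i$ but not in $\Lambda_i$.

Let $L$ be a Lipschitz constant of the Hamiltonian vector fields near $\M_0$. Take an unstable disc of radius $c\delta e^{-L(t'+T_1)}$ around $x(t'+T_1)$. If $c$ is small, the trajectories of its points are within $\delta$ of $x(t)$ on $[0,t']$. By Lemma~\ref{Le:discs}(ii), the disc grows to radius $\rho$ in a time $O(t'+1)$.
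\qed

\section{Drift of the speeds and of a cold particle\label{Se:drift}}

Fix $i_0\in I$, and let a hat denote omission of the component $i_0$. It is enough to control $\hat r$, since $r_{i_0}$ is then determined by conservation of energy.

Given $r^0$ and $l\in I\setminus\{i_0\}$, take the two measures on $\Lambda_{i_0}\times\Lambda_l$ provided by [A2] for $s=r^0_l/r^0_{i_0}$. Multiply them by arbitrary invariant probability measures on the other horseshoes, and call the results $\nu_l^\pm$. If two particles are independent and have $\varphi^t$-invariant distributions, their interaction contributes nothing to $b$. Hence, with suitable labelling, $\hat b(\nu_l^\pm)$ is a positive multiple of $\pm e_l$, where $e_l$ is a coordinate vector.

To approach a target $\hat r^*$ we use the following {\em feedback rule}. Choose the component $l$ of $d=\hat r-\hat r^*$ with the largest modulus, and the sign opposite to that of $d_l$. Then $d\cdot\hat b(\nu_l^\pm)\le-c_1|d|$ with a constant $c_1>0$. Make a step with a measure $\nu$ such that $\hat b(\nu)=\kappa\,\hat b(\nu_l^\pm)$, where $\kappa\in(0,1]$ is fixed. If $\beta\le c_1\kappa/2$, then \eqref{Eq:stepr} gives
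\begin{equation}\label{Eq:feedback}
|\bar d|^2\le|d|^2-c_1\kappa\,\eps t\,|d|+C(\eps t)^2 .
\end{equation}
So $|d|$ decreases at a rate of order $\eps$ until it is $O(\eps)$, and afterwards it remains $O(\eps)$.

\begin{Lemma}\label{Le:speeds}
Suppose that all particles are fast and that $r',r''$ are joined by a path in $\Delta$ inside the interior of $R$. Let $y^*\in\bL$ and $\beta>0$. There is $C>0$ such that the following holds for small $\eps$.

If $D$ is a ready disc with speeds sufficiently close to $r'$, and $t\ge C\eps^{-1}$, then $\Phi^t(D)$ contains a ready disc whose centre has $\dist(y,y^*)\le\beta$. The trajectories which end in this disc satisfy $y\in\N$ on $[0,t]$ and $r=r''+O(\eps)$ on $[C\eps^{-1},t]$, uniformly in $t$.
\end{Lemma}

\pf At each point $r^0$ of the path apply Lemma~\ref{Le:step} to the measures $\nu_l^\pm$, with accuracy $\min\{\beta,c_1/2\}$. Finitely many of the neighbourhoods $\mathcal O$ cover the path. Choose successive targets along the path whose spacing is much smaller than a Lebesgue number of this cover, and approach them in turn by the feedback rule with $\kappa=1$. By \eqref{Eq:feedback} and conservation of energy, each passage stays in one $\mathcal O$ and takes a time $O(\eps^{-1})$. Then keep the target $r''$ for the remaining time. Any time greater than $T$ is a sum of step lengths from $[T,2T]$.
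\qed

Now suppose that there is a cold particle. Put $r^0=(1,\dots,1)/\sqrt{N-1}$, and let $R$ be a compact neighbourhood of $r^0$.

\begin{Lemma}\label{Le:cold}
There are arbitrarily small $\sigma>0$ with the following property. For every hyperbolic closed orbit $\gamma\subset Y$ there is $C>0$ such that the following holds.

Suppose that we are given ready discs with $\hat r=\hat r^0+o(1)$ and $|P|=1+o(1)$ as $\eps\to0$. Then for small $\eps$ and any $t$ there is a trajectory which starts in the given disc and satisfies
\begin{align*}
&y\in\N,\quad \hat r=\hat r^0+o(1),\quad |P|=1+o(1)&&\text{on }[0,t],\\
&\dist(z,\gamma)=o(1)&&\text{on }[C\eps^{-1},t],
\end{align*}
uniformly in $t$.
\end{Lemma}

\pf We first show that the cold particle can follow any pseudo-orbit of a reference flow with jumps of a small fixed multiple of $\mu$. Then we find such a pseudo-orbit leading to $\gamma$.

\smallskip
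{\em The controls.} Take $\lambda_a$ and $J_a$ from [A1] for the horseshoe $\Lambda_{i_0}$, and let $\bar\lambda$ be the barycentre of the $\lambda_a$. For $u\in\R^{2n}$ in a small ball $|u|\le u_0$, the measure $\bar\lambda+\sum u_a(\lambda_a-\lambda_0)$ is a convex combination of the $\lambda_a$. Let $\nu_u$ be its product with fixed invariant probability measures on the other horseshoes. Then
\[
b(\nu_u)=0,\qquad \xi(\nu_u,\cdot)=X_{J_*}+\sum_au_aX_{J_a},
\]
where $J_*(q)=\sum_{i\in I}\int V(\pi y_i,q)\,d\nu_0$. The reference flow $\Psi_\mu^\tau$ is the flow of the Hamiltonian $K+\mu J_*$.

For a function $u:[0,1]\to\R^{2n}$ put
\[
\mathcal A_zu=\int_0^1D\Psi^{1-\tau}\sum_au_a(\tau)X_{J_a}(\Psi^\tau z)\,d\tau .
\]
This linear map is onto $T_{\Psi^1z}(T^*Q)$. Indeed, by [A1] the vectors $X_{J_a}$ span the vertical subspace, which is Lagrangian. If $w$ is symplectically orthogonal to the image of $\mathcal A_z$, then $D\Psi^{\tau-1}w$ is vertical for all $\tau\in[0,1]$. The corresponding Jacobi field vanishes identically, so $w=0$.

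By compactness there are $c_0,C_1>0$ such that, for $\frac23\le|P|\le\frac32$, every vector of length at most $c_0$ equals $\mathcal A_zu$ for a control with $|u|\le u_0$ and $|u'|\le C_1$.

\smallskip
{\em One block.} Apply Lemma~\ref{Le:step} to the finite family consisting of the $\nu_l^\pm$ and the product measures built from the $\lambda_a$. Choose $\sigma$ so that $h=\sigma T$ is the reciprocal of an integer. A block consists of $1/h$ steps of length $T$. In its $k$-th step we use the measure
\[
\nu=(1-\kappa)\nu_{u(kh)}+\kappa\nu_l^\pm,
\]
where $l$ and the sign are given by the feedback rule with target $\hat r^0$. If $N=2$, there is no $\hat r$ and we simply use $\nu_{u(kh)}$. By \eqref{Eq:stepz},
\[
\bar z=\Psi^hz+\mu h\Bigl(X_{J_*}+\sum_au_a(kh)X_{J_a}\Bigr)(z)+O\bigl((\kappa+\beta)\mu h\bigr).
\]
We compose these maps and expand to first order in $\mu$. The terms with $X_{J_*}$ form a Riemann sum for the first variation of $\Psi^1_\mu z$, and the terms with $X_{J_a}$ form a Riemann sum for $\mathcal A_zu$. So the block takes $z$ to
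\begin{equation}\label{Eq:block}
\Psi_\mu^1z+\mu\mathcal A_zu+O\bigl((\kappa+\beta+h)\mu\bigr)+o(\mu),\qquad\mu\to0 .
\end{equation}
The constant in $O(\cdot)$ does not depend on $\kappa$, $\beta$ or $h$.

Let $L$ be a Lipschitz constant of $\Psi_\mu^1$ near $Y$, and put $\theta=c_0/(3L)$. We choose the constants in the following order. First we take $\kappa$ small, and then $\beta\le c_1\kappa/2$ small. This determines $T$ and $\mathcal O$. Next we take $\sigma$ so small that $h$ is small and $\mathcal O$ contains the speeds given by $\hat r=\hat r^0$ and $|r|^2=1-\sigma^2$. Finally we let $\eps$, and hence $\mu$, tend to zero. In this way the total error in \eqref{Eq:block} is made less than $\theta\mu$.

Let $z_0,z_1,\dots$ be points with $|P|=1+o(1)$ such that
\begin{equation}\label{Eq:pseudo}
\dist(\Psi^1_\mu z_k,z_{k+1})\le c_0\mu/3 .
\end{equation}
If $\dist(z,z_k)\le\theta\mu$, then $\dist(\Psi^1_\mu z,z_{k+1})\le2c_0\mu/3$. By \eqref{Eq:block}, a suitable control brings $z$ within $\theta\mu$ of $z_{k+1}$. Meanwhile \eqref{Eq:feedback} keeps $\hat r=\hat r^0+o(1)$, and conservation of energy gives $|r|^2=1-\sigma^2+o(1)$. So $r$ stays in $\mathcal O$, and the sequence $z_k$ can be followed for as long as we wish.

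\smallskip
{\em The pseudo-orbit.} Let $z_0$ be the $z$-component of the centre of the given disc, and let $\Sigma$ be the level of $K+\mu J_*$ through $z_0$. It is a connected manifold of dimension $e=2n-1$. As $\eps\to0$, it converges to $Y$ together with its induced metric and its normalised invariant volume. The hyperbolic orbit $\gamma$ has a continuation $\gamma_\eps\subset\Sigma$, which converges to $\gamma$.

We use a standard volume argument. Put $a=c_0\mu/3$, and let $E^{+}$ denote the $a$-neighbourhood of a non-empty set $E\subset\Sigma$. The isoperimetric inequality gives
\[
(\vol E^{+})^{1/e}\ge(\vol E)^{1/e}+ca\qquad\text{whenever }\vol E^{+}\le\tfrac12,
\]
with $c>0$ independent of $\eps$. Fix $z_*\in\gamma_\eps$ and define
\[
E_0=\{z_0\},\quad E_{k+1}=(\Psi^1_\mu E_k)^{+},\qquad F_0=\{z_*\},\quad F_{k+1}=\Psi_\mu^{-1}(F_k^{+}).
\]
Since $\Psi_\mu^1$ preserves volume, both sets have volume greater than $\frac12$ after $O(\mu^{-1})$ iterations, and then they intersect. This gives a sequence from $z_0$ to $z_*$ which satisfies \eqref{Eq:pseudo}. We continue it by the orbit of $z_*$.

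A block takes the time $\sigma^{-1}$, so $z_*$ is reached in a time $O(\sigma^{-1}\mu^{-1})=O(\eps^{-1})$. During the $k$-th block, $z$ stays within $O(\mu)$ of the arc $\Psi_\mu^\tau z_k$, $0\le\tau\le1$. So the required estimates also hold at intermediate times.
\qed

The proof uses no information about the geodesic flow between the initial point and $\gamma$. In particular, the cold particle crosses any KAM tori which lie in its way.

\section{Proof of Theorems~\ref{Thm:main} and \ref{Thm:gen}\label{Se:proof}}

\noindent{\em Replacing one horseshoe.} Suppose that at a time $t\ge0$ we have a ready disc $D$, in a regime where all particles are fast and the horseshoes are $\Lambda_1,\dots,\Lambda_N$. Fix an index $j$, a horseshoe $\Lambda_j'\in\mathcal F$ and $\delta'>0$. We claim that at some time $O(t+\eps^{-1})$ there is a ready disc for the list with $\Lambda_j$ replaced by $\Lambda_j'$, all of whose trajectories are $\delta'$-close on $[0,t]$ to trajectories through $D$.

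Consider the regime in which $j$ is cold and the other horseshoes are unchanged. Take $\sigma$ from Lemma~\ref{Le:cold}. Let $r^\sigma\in\Delta$ have the component $\sigma$ at $j$ and the components $1/\sqrt{N-1}$ at all indices other than $j$ and $i_0$.

The number $\sigma$ depends only on $V$ and on the horseshoes of the fast particles. So all these numbers can be fixed before we choose the sets $R$ for the regimes without a cold particle. In each such regime we take for $R$ a compact neighbourhood of a path in $\Delta$ through the finitely many speed vectors used in that regime.

The replacement has three stages.
\begin{enumerate}
\item By Lemma~\ref{Le:speeds}, a trajectory from $D$ reaches the speeds $r^\sigma+O(\eps)$ at a time $t+O(\eps^{-1})$. It keeps them for as long as we need, with all $y_i$ in isolating neighbourhoods of the $\Lambda_i$. Lemma~\ref{Le:restart}, with accuracy $\delta'/2$, then gives a ready disc of the cold regime at a time $O(t+\eps^{-1})$. On this disc $\hat r=\hat r^0+o(1)$ and $|P|=1+o(1)$.

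\item Apply Lemma~\ref{Le:cold} to a closed orbit $\gamma\subset\Lambda_j'$. After a further time $O(\eps^{-1})$, and then for as long as we need, the speeds are $r^\sigma+o(1)$, the point $y_j$ is in an isolating neighbourhood of $\Lambda_j'$, and the other $y_i$ are in isolating neighbourhoods of the $\Lambda_i$.

\item Lemma~\ref{Le:restart}, with accuracy $\delta'/2$, gives a ready disc of the regime in which all particles are fast and the $j$-th horseshoe is $\Lambda_j'$.
\end{enumerate}
This proves the claim.

\medskip
\noindent{\em Proof of Theorem~\ref{Thm:gen}.} Genericity was proved in Section~\ref{Se:gen}. Choose points $(r^k,y^k)\in U_k$ with $r^k\in\Delta$ and $y_i^k\in\Lambda_i^k\in\mathcal F$. Choose $\delta>0$ so that their $3\delta$-neighbourhoods lie in $U_k$. We use finitely many regimes, and in each of them we take $\rho$ so small that ready discs have diameter less than $\delta$ in $T^*Q^N$.

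By Lemma~\ref{Le:discs}(i), at time $t_1=0$ there is a ready disc whose centre is $O(\eps)$-close to $(r^1,y^1)$. Suppose that at time $t_k$ we have a ready disc for the horseshoes $\Lambda_i^k$, with centre within $\delta$ of $(r^k,y^k)$. We replace these horseshoes by the $\Lambda_i^{k+1}$ one at a time, using $\delta'=\delta/(Nm)$. The replacements are completed by a time $C'(t_k+\eps^{-1})$, where $C'$ does not depend on $t_k$ or $\eps$. If $t_{k+1}\ge C(t_k+\eps^{-1})$ and $C$ is large, Lemma~\ref{Le:speeds} gives a ready disc at the time $t_{k+1}$ whose centre is within $\delta$ of $(r^{k+1},y^{k+1})$.

Let $x(t)$ be the trajectory through the centre of the last disc. There are fewer than $Nm$ replacements, and each changes the past by at most $\delta'$. So $x(t_k)$ is within $\delta$ of the disc constructed at time $t_k$. Hence $x(t_k)\in U_k$ for all $k$.
\qed

\noindent{\em Proof of Theorem~\ref{Thm:main}.} A residual set of $C^\infty$ metrics on a closed surface has the following three properties.
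\begin{itemize}
\item Closed orbits are dense in $Y$ \cite{LU,LL}.
\item Every closed orbit is hyperbolic or is accumulated by hyperbolic closed orbits. This follows from generic non-degeneracy and generic twist at elliptic orbits; see the introductions of \cite{CO,CHR}.
\item Every hyperbolic closed orbit has a transversal homoclinic orbit. This is Theorem~A of \cite{CO}, which applies to all Kupka--Smale metrics.
\end{itemize}
By the Smale--Birkhoff theorem, every hyperbolic closed orbit then lies in a transitive, locally maximal hyperbolic set $\Lambda$ which is not a single orbit.

We recall why $\Lambda$ is mixing. Otherwise the flow on $\Lambda$ is a suspension with a constant roof $T$ \cite{Bow}. The suspension phase is constant on strong stable and strong unstable sets. Take a small non-degenerate rectangle in a cross-section, with vertices in $\Lambda$ and sides on stable and unstable curves. Lift its boundary to a path along strong stable and strong unstable manifolds. The ends of this path differ by a time shift $\tau\in T\mathbb Z$. The form $p\,dq$ vanishes on the path and equals $1$ on $X$, so by Stokes' theorem $|\tau|$ is the symplectic area of the rectangle. This area is positive and can be made less than $T$, which is a contradiction.

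Thus horseshoes are dense in $Y$, and we can choose a countable family $\mathcal F$ with dense union. Since $\Delta\times Y^N$ is dense in $\M_0$, every open set which intersects $\M_0$ contains a point of the kind required in Theorem~\ref{Thm:gen}. Assumptions [A1] and [A2] do not involve $N$, so one residual set of potentials serves all $N\ge2$.
\qed

\section{Final remarks}

Assumptions [A1] and [A2] do not change when a function $U(q)+U(q')$ is added to $V$. So the results remain true, with the same potentials $V$, in the presence of an arbitrary $C^3$ external field $\eps\sum_iU(q_i)$.

The assumption $n=2$ was used only to show that horseshoes are dense in $Y$. By Theorem~\ref{Thm:gen}, the conclusion of Theorem~\ref{Thm:main} holds for every metric with this property, in any dimension. We do not know whether the property is $C^\infty$-generic for $n\ge3$.

We have not proved the existence of a dense trajectory for a fixed $\eps$, and the proof gives no estimate of $\eps_0$ in terms of $\delta$. It also says nothing about initial conditions which are typical for the Liouville measure. The waiting time in Lemma~\ref{Le:restart} is proportional to the whole preceding time, so the construction does not control time averages. It would be interesting to know whether a generic gas has trajectories whose time averages approach the microcanonical ones as $\eps\to0$.

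\end{document}
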